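\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{exm}[thrm]{Example}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
A hypersurface of a hyper-K\"ahler manifold carries three closed 2-forms. We prove that every closed connected manifold of dimension $4n+3\geq 7$ with an abstract, strictly pseudoconvex triple of this kind is the boundary of a unique compact hyper-K\"ahler space with finitely many singular points. No analyticity, symmetry or closeness to a model is assumed, and the statement is false in dimension three. It follows that hyper-K\"ahler metrics of real dimension at least eight extend across compact holes in Stein manifolds. We also obtain global quaternionic K\"ahler fillings of quaternionic contact manifolds with a positive regular circle action.
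\end{abstract}

\title{Strictly pseudoconvex boundaries of hyper-K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
An $Sp(n)$-hypo structure (abbr. hypo structure) on a manifold $M$ of dimension $4n+3$ is a triple of closed 2-forms modelled at each point on the restriction of the three K\"ahler forms of $\HH^{n+1}$ to a hyperplane, cf. \cite{CS,AFISUV}. Every oriented hypersurface of a hyper-K\"ahler manifold has one. Ivanov, Minchev and Vassilev \cite{IMV} studied the embedding problem for quaternionic contact (qc) manifolds and found that the qc condition leaves very few hypersurfaces. They are all qc-conformal to qc-Einstein spaces, and in $\HH^{n+1}$ they are quadrics; see also \cite{IMV2}. In this paper we replace the qc condition by an open convexity condition and solve the embedding problem in its global form, where $M$ has to be the whole boundary of a compact hyper-K\"ahler space.

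A hypo structure determines a family of CR structures $M_a$, $a\in S^2$. We call it \emph{strictly pseudoconvex} if at least one of them is. Our main result is the following, see Definition~\ref{d:filling} for the precise meaning of the singularities.

\begin{thrm}\label{t:main}
Let $M$ be a closed connected strictly pseudoconvex hypo manifold of class $C^\infty$ and dimension $4n+3\geq7$. Then $M$ is the boundary of a compact hyper-K\"ahler space $X$ with finitely many singular points, and $X$ is unique up to an isomorphism fixing $M$.

For all but countably many $a$ for which $M_a$ is strictly pseudoconvex, $(X,J_a)$ is the Stein filling of $M_a$ and has symplectic singularities. The space $X$ is smooth if and only if one of the strictly pseudoconvex $M_a$ bounds a Stein manifold.
\end{thrm}

This is a hyper-K\"ahler counterpart of the filling theorem of Boutet de Monvel and Harvey--Lawson \cite{BdM,HL}. Singular points do occur, and the theorem fails for $n=0$, see Example~\ref{ex}.

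The earlier existence results known to us are local or perturbative. For real analytic data, Cauchy problems of this type can be solved in a thin neighborhood of $M$ \cite{CS,AMM}, while Bryant \cite{Br} showed that smooth data need not come from a two-sided hypersurface. In dimension four the filling problem was posed by Fine, Lotay and Singer \cite{FLS}, who determined which infinitesimal deformations of a boundary can be filled. It belongs to Donaldson's program on special holonomy with boundary \cite{Don}, and Liu \cite{Liu} proved a compactness theorem for it. The closest result in higher dimensions concerns quaternionic K\"ahler metrics. Biquard \cite{Biq2} proved that qc structures close to the standard one on $S^{4n+3}$, $n\geq1$, are filled by such metrics on the ball (for $n=1$ under the integrability condition of \cite{Du}), although the corresponding statement on $S^3$ is false.

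Our second result is a Hartogs theorem for the metric itself. Nothing is assumed about its behavior near the hole.

\begin{thrm}\label{t:hartogs}
Let $(K,J_1)$ be a connected Stein manifold of complex dimension at least four and $C\subset K$ a compact set with connected complement. Every hyper-K\"ahler structure $(G,J_1,J_2,J_3)$ on $K\setminus C$ extends to a smooth hyper-K\"ahler structure on $K$.
\end{thrm}

The Eguchi--Hanson metric, lifted to $\CC^2\setminus\{0\}$, shows that the restriction on the dimension is needed. Calabi's $U(k)$-invariant metrics on $\CC^k\setminus\{0\}$ show that there is no such theorem for Ricci-flat K\"ahler metrics in any dimension $k\geq2$.

Theorem~\ref{t:main} also applies to qc manifolds that need not be qc-Einstein. A real analytic qc manifold is the conformal infinity of a quaternionic K\"ahler metric on a collar \cite{Biq1,Du}. Given a suitable symmetry we obtain a global filling, for smooth structures that may be far from the sphere.

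\begin{thrm}\label{t:qc}
A closed connected qc manifold of dimension at least seven with a positive regular circle action (Definition~\ref{d:action}) is the conformal infinity of a quaternionic K\"ahler orbifold $W$ of negative scalar curvature. Here $W$ arises by the HK/QK correspondence from the regular part of a compact space $X$ as in Theorem~\ref{t:main}. Its metric is complete except possibly at finitely many ends, one for each singular point of $X$.
\end{thrm}

Our approach is motivated by the construction of closed hyper-K\"ahler manifolds from Yau's theorem. We fill a generic $M_a$ by a holomorphic symplectic Stein space and solve the Dirichlet problem for a Ricci-flat K\"ahler metric. The difficulty is that the problem is overdetermined: the potential must also satisfy a Neumann condition, and the symplectic form must be parallel. Both follow from the single integral inequality \eqref{e:key}. That inequality rests on a version with boundary of Fujiki's relation \cite{Fuj}, which we obtain by comparing the Stein fillings of uncountably many $M_a$. The use of a generic complex structure, and of a pointwise inequality whose integral is cohomological, has a model in Verbitsky's work on trianalytic subvarieties \cite{Ver}.

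\begin{conv}\hfill
\begin{enumerate}[a)]
\item We put $m=n+1$. Except in Example~\ref{ex}, $m\geq 2$.
\item The index $s$ ranges over $1,2,3$, and $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.
\item For a triple $F_s$ and $x\in\CC^3$ we write $F_x=\sum x_sF_s$. A vector $a\in S^2$ is completed to a positive orthonormal basis $(a,b,c)$ of $\R^3$.
\item $d^cu=-du\circ J$, and psh stands for plurisubharmonic.
\item Smooth means $C^\infty$ up to the boundary $M$, and $\iota$ is the inclusion of $M$.
\end{enumerate}
\end{conv}

\section{Preliminaries}
\subsection{Hypo manifolds}
In coordinates $z_p=x_p+\ii y_p$ on $\HH^m=\CC^{2m}$, the K\"ahler forms $\Phi_s=G(J_s\cdot,\cdot)$ of the flat metric $G$ are
\begin{equation}\label{e:standard}
\Phi_1=e_1+\dots+e_{2m},\quad e_p=dx_p\wedge dy_p,\qquad \Phi_2+\ii\Phi_3=\sum_{l=1}^m dz_{2l-1}\wedge dz_{2l}.
\end{equation}
A triple of 2-forms on a vector space is \emph{standard} if it has this form in some linear coordinates. By \cite[Lemma 6.8]{Hit}, a hyper-K\"ahler structure is the same as a triple of closed 2-forms which is standard at every point. Away from the boundary it is real analytic in the holomorphic coordinates of any $J_a$.

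\begin{dfn}
A hypo structure on an oriented manifold $M^{4n+3}$ is a triple of closed 2-forms $F_s$ such that, for every $p\in M$, some linear embedding $T_pM\to\HH^m$ pulls $\Phi_s$ back to $F_s$.
\end{dfn}

Let $N$ be the unit normal of $T_pM$ in $\HH^m$ which induces the orientation of $M$ as an outward normal. Put $\xi_s=J_sN$, $\eta_s=G(\xi_s,\cdot)$ and $H=\bigcap\ker\eta_s\subset TM$. Then
\begin{equation}\label{e:F}
F_i=\omega_i+\eta_j\wedge\eta_k,\qquad \xi_s\lrcorner\,\omega_i=0,
\end{equation}
where $(\omega_s)$ is a standard triple on $H$. These tensors do not depend on the embedding, see Lemma~\ref{l:app}. The volume form of $M$ is $d\sigma=\eta_a\wedge F_a^{2m-1}/(2m-1)!$ for any $a\in S^2$.

The CR structure $M_a$ is $(\ker\eta_a,J_a)$. It is integrable, because its $(0,1)$-bundle is the kernel of the closed form $F_b+\ii F_c$. Its Levi form is the Hermitian endomorphism $L_a$ of $\ker\eta_a$ defined by
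\[
d\eta_a(A,B)=F_a(L_aA,B),\qquad A,B\in\ker\eta_a.
\]
We say that $M$ is \emph{strictly pseudoconvex} if the open set $\cA=\{a\in S^2: L_a>0\}$ is not empty. Reversing the orientation changes the sign of $L_a$. For a hypersurface of a hyper-K\"ahler manifold with Levi-Civita connection $D$ we have $d\eta_a(A,J_aA)=G(D_AN,A)+G(D_{J_aA}N,J_aA)$, so $\cA=S^2$ when the hypersurface is strictly convex.

\subsection{Stein fillings}\label{ss:stein}
Let $M$ be a closed connected strictly pseudoconvex CR manifold of dimension $4m-1\geq7$. We shall use the following classical facts.
\begin{enumerate}[(A)]
\item \cite{BdM,HL,Oh,Ro} There are a normal Stein space $Y^+$ and a smooth strictly psh function $\rho$ on it such that $Y=\{\rho\leq0\}$ is compact and connected, with smooth CR boundary $M$ on which $d\rho\neq0$. The singular set $\Sigma$ is finite and lies in $\{\rho<0\}$. We call $Y$ the \emph{Stein filling} of $M$, and put $Y^\circ=Y\setminus\Sigma$, a manifold with boundary $M$.
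\item An integrable almost complex structure on a manifold with strictly pseudoconvex boundary has holomorphic coordinates up to the boundary \cite{Cat}. By Lewy's theorem, smooth CR sections of holomorphic bundles extend holomorphically and smoothly to the inner side. Hence two such manifolds with boundary $M$ have biholomorphic collars, and by Hartogs' theorem the Stein filling is unique.
\item \cite[Th\'eor\`eme 15]{AG} Let $\psi:U\to(-\infty,0)$ be a smooth proper function on a complex manifold whose Levi form has at least two positive eigenvalues everywhere. Then the holomorphic sections over $\{\psi>-\delta\}$, $\delta>0$, of a holomorphic vector bundle on $U$ extend to $U$.
\item If $Y$ is smooth, then so are the Stein fillings of the nearby members of any smooth family of CR structures through $M$, and they are diffeomorphic to $Y$. Indeed, $H^{0,1}(M)=0$ by \cite{KR}. Tanaka's stability theorem \cite{Ta} then deforms the embedding $M\subset Y^+\subset\CC^r$ to CR embeddings of the nearby structures. A holomorphic retraction of a neighborhood of $Y^+$ onto $Y^+$ brings these back into $Y^+$.
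\end{enumerate}

Fix a resolution $\pi:\tilde Y\to Y$ which is the blow-up of an ideal with zero set $\Sigma$, such that $E=\pi^{-1}(\Sigma)$ is a divisor with simple normal crossings. We identify $Y^\circ$ with $\tilde Y\setminus E$.

\begin{lemma}\label{l:psi}
There is a smooth proper function $\psi:Y^\circ\to(-\infty,0]$, equal to a positive multiple of $\rho$ near $M$, such that $\gamma=dd^c\psi$ extends to a K\"ahler form on $\tilde Y$. In local coordinates with $E=\{z_1\cdots z_q=0\}$,
\begin{equation}\label{e:psi}
\psi=\sum_{p=1}^qc_p\log|z_p|^2+\text{smooth},\qquad c_p>0,\quad 2m\sum c_p\leq1.
\end{equation}
Moreover, $H^l(Y^\circ,M)=0$ for $l\leq3$, with any coefficients.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_r$ generate the ideal near $\Sigma$ and let $\chi$ be a cut-off function equal to $1$ near $\Sigma$. Take $\psi=\delta(\rho+\delta\chi\log\sum|f_l|^2)$ with $\delta>0$ small. This function has no critical points near $M$ or $E$, so a small compactly supported perturbation makes it a strictly psh Morse function. The critical points of $-\psi$ then have index at least $2m$. Thus $Y^\circ$ is obtained from $M$, up to homotopy, by attaching cells of dimension at least $2m\geq4$.
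\end{proof}

\subsection{Hyper-K\"ahler fillings}
From now until the end of Section~\ref{S:unique}, $M$ is as in Theorem~\ref{t:main}, and $Y_a$ is the Stein filling of $M_a$, $a\in\cA$.

\begin{dfn}\label{d:filling}
A compact hyper-K\"ahler space with boundary $M$, or a hyper-K\"ahler filling of $M$, is a compact connected space $X$ with a finite subset $\Sigma$ such that
\begin{enumerate}[i)]
\item $X^\circ=X\setminus\Sigma$ is a smooth hyper-K\"ahler manifold with oriented boundary $M$, and $\iota^*\Phi_s=F_s$;
\item for some $a\in\cA$, the complex structure $J_a$ makes $X\setminus M$ a normal Stein space with singular set $\Sigma$, and $\Phi_a$ has a bounded potential near each point of $\Sigma$.
\end{enumerate}
\end{dfn}

By (B), condition ii) identifies $(X,J_a)$ with $Y_a$. The condition is automatic when $\Sigma$ is empty. Indeed, $(X\setminus M,J_a)$ is then Stein unless it contains a compact curve $\Gamma$. For such a curve the vector $(\int_\Gamma\Phi_s)_s$ is a positive multiple of $a$, and this can happen only for countably many $a$.

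\section{Hyper-K\"ahler metrics on Stein fillings}\label{S:exist}
The existence part of Theorem~\ref{t:main} is contained in the following more precise statement.

\begin{thrm}\label{t:exist}
For all but countably many $a\in\cA$, the Stein filling $Y_a$ has symplectic singularities, and $Y_a^\circ$ carries a smooth hyper-K\"ahler structure with $\iota^*\Phi_s=F_s$ for which $J_a$ is the given complex structure and $\Phi_a$ has bounded potentials near $\Sigma$.
\end{thrm}

We first show that neither the singular points nor the restriction on the dimension can be avoided.

\begin{exm}\label{ex} 3-Sasakian manifolds and left-invariant structures on $S^3$.
\end{exm}
\noindent A closed 3-Sasakian manifold is a hypo manifold with $F_s=\frac12d\eta_s$ and $L_a=2$. Its filling is the truncated metric cone, which is singular unless the manifold is the round sphere.

For $n=0$, let $\sigma_s$ be left-invariant forms on $S^3$ with $d\sigma_i=2\sigma_j\wedge\sigma_k$. Put $F_i=\kappa_i\,\sigma_j\wedge\sigma_k$, with positive constants $\kappa_i$ that are not all equal. With a suitable orientation every $M_a$ is strictly pseudoconvex. The induced metric is conformal to the bi-invariant one on at most two left-invariant plane fields. So, with at most four exceptions, $M_a$ is one of Rossi's non-fillable CR spheres \cite{Ro}. For an exceptional $a$ the Stein filling is the smooth ball, and a hyper-K\"ahler filling on it would fill all the other CR structures too. Hence there is no hyper-K\"ahler filling.

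\subsection{Proof of Theorem~\ref{t:exist}}
For a non-degenerate $(2,0)$-form $\Omega$ in complex dimension $2m$ we set
\begin{equation}\label{e:mu}
\mu=\frac{(\Omega\wedge\bar\Omega)^m}{4^m(m!)^2},\qquad
\Theta=\frac{(\Omega\wedge\bar\Omega)^{m-1}}{4^{m-1}((m-1)!)^2}.
\end{equation}
We shall recognize hyper-K\"ahler structures by the following algebraic lemma.

\begin{lemma}\label{l:alg}
Let $\Phi$ be a positive $(1,1)$-form. Then $\Phi^2\wedge\Theta>0$. If $\Phi^{2m}=(2m)!\,\mu$, then
\[
\tfrac12\Phi^2\wedge\Theta\geq m\mu,
\]
with equality if and only if $(\Phi,\operatorname{Re}\Omega,\operatorname{Im}\Omega)$ is standard. For the triple \eqref{e:standard} we have $e_1\wedge\Theta=e_1\wedge e_3\wedge e_4\wedge\dots\wedge e_{2m}$.
\end{lemma}

\begin{proof}
Choose coordinates with $\Phi=\sum e_p$ and $\Omega=\sum\lambda_l\,dz_{2l-1}\wedge dz_{2l}$, $\lambda_l>0$. Since $dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2=4e_1\wedge e_2$, we find
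\[
\mu=\Big(\prod\lambda_l^2\Big)\frac{\Phi^{2m}}{(2m)!},\qquad \tfrac12\Phi^2\wedge\Theta=\Big(\sum\lambda_l^{-2}\Big)\mu.
\]
If $\prod\lambda_l=1$, then $\sum\lambda_l^{-2}\geq m$, with equality exactly when all $\lambda_l=1$. For the last claim, note that only one term of $\Omega^{m-1}$ is free of $dz_1$.
\end{proof}

When $a\in\cA$ is fixed we rotate the triple so that $a=(1,0,0)$, and write $Y=Y_a$. The bundle $TY|_M$ is identified with $\R N\oplus TM$ by the complex linear extension of the identity of $TM$. For a function $u$ vanishing on $M$ we have
\begin{equation}\label{e:dcu}
\iota^*d^cu=du(N)\,\eta_1.
\end{equation}
Applied to $\rho$, this formula and $L_a>0$ show that $N$ points outward. So every $Y_a$ induces the given orientation of $M$.

\begin{lemma}\label{l:Omega}
There is a closed holomorphic 2-form $\Omega$ on $\tilde Y$, smooth up to $M$ and non-degenerate on $Y^\circ$, with $\iota^*\Omega=F_2+\ii F_3$. The singularities of $Y$ are symplectic and rational, and $\Omega$ is exact near $E$.
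\end{lemma}

\begin{proof}
The projection $TM\otimes\CC\to T^{1,0}Y|_M$ is onto, so a $(p,0)$-form at a point of $M$ is determined by its pull-back to $M$. By the definition of a hypo structure, $F_2+\ii F_3$ is the pull-back of a non-degenerate $(2,0)$-form along $M$. Extend this form to a smooth $(2,0)$-form $\Omega'$. For $\bar A\in T^{0,1}M$, the $(2,0)$-form $\bar A\lrcorner\,\dbar\Omega'=\bar A\lrcorner\, d\Omega'$ has zero pull-back, so it vanishes. Thus $\Omega'|_M$ is a CR section. By (B) and (C) it extends to a holomorphic form $\Omega$ on $Y^\circ$.

The holomorphic form $d\Omega$ vanishes along $M$, hence everywhere. The zero set of $\Omega^m$ avoids a collar of $M$. If it were not empty, its closure would be a compact hypersurface of a Stein space, which is impossible.

By Flenner's theorem \cite{Fl}, a holomorphic $p$-form on the regular part of a normal variety extends to a resolution if $p<\operatorname{codim}\Sigma-1$. This applies to $\Omega$, since isolated singularities are algebraic and $2m\geq4$. So the singularities are symplectic in the sense of Beauville, and therefore rational \cite[Proposition 1.3]{Bea}, that is, $R^q\pi_*\mathcal O=0$ for $q>0$.

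The exactness is a known consequence, cf. \cite{Nam,Kal}, and we recall the argument. The map $H^2(E,\CC)\to H^2(E,\mathcal O_E)$ is the projection onto $\mathrm{Gr}^0_F$ of the mixed Hodge structure. It factors through $R^2\pi_*\mathcal O=0$. Hence the Hodge numbers $h^{0,q}=h^{q,0}$ of $H^2(E)$ vanish, and $H^2(E)$ is pure of type $(1,1)$. It therefore injects into the $(1,1)$-part of the cohomology of the components of $E$. On each component $\Omega$ has type $(2,0)$, so its class in $H^2(E,\CC)$ is zero. Finally, $E$ is a deformation retract of a neighborhood.
\end{proof}

The next lemma is the only place in the proof of Theorem~\ref{t:exist} where different values of $a$ are compared. A compactly supported form on $Y_a^\circ$ vanishes near $\Sigma$, but not necessarily near $M$.

\begin{lemma}\label{l:fujiki}
For all but countably many $a\in\cA$, there are closed compactly supported 2-forms $\tilde F_s$ on $Y_a^\circ$ with $\iota^*\tilde F_s=F_s$, and for every such choice
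\begin{equation}\label{e:fujiki}
P_a(x):=\int_{Y_a^\circ}\tilde F_x^{\,2m}=\mathrm{const}\cdot(x_1^2+x_2^2+x_3^2)^m,\qquad x\in\CC^3.
\end{equation}
\end{lemma}

\begin{proof}
{\it (i) Existence of the extensions.} Let $\Lambda_a$ be the image of $H^2_c(Y_a^\circ,\R)\to H^2(M,\R)$. This subspace is defined over $\mathbb Q$, and a closed 2-form on $M$ has a closed compactly supported extension exactly when its class lies in $\Lambda_a$. By Lemma~\ref{l:Omega} we can write $\Omega=d\lambda$ near $E$. With a cut-off function $\chi$, the form
\begin{equation}\label{e:cut}
\tilde F_b+\ii\tilde F_c=\Omega-d(\chi\lambda)
\end{equation}
is such an extension of $F_b+\ii F_c$. So, if $[F_a]\notin\Lambda_a$, then $\{x\in\R^3:[F_x]\in\Lambda_a\}=a^\perp$, and $\Lambda_a$ determines $\pm a$. There are only countably many rational subspaces. Hence all three forms extend for $a$ in a set $\cA'$ with countable complement in $\cA$.

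{\it (ii) The polynomials $P_a$, $a\in\cA'$, form a countable set.} Since $H^2(Y_a^\circ,M)=0$, two choices of extensions satisfy $\tilde F_x-\tilde F'_x=d\beta$ with $\iota^*\beta=0$. Then $\tilde F_x^{2m}-(\tilde F'_x)^{2m}$ is the differential of $\beta\wedge\sum_l\tilde F_x^{\,l}\wedge(\tilde F'_x)^{2m-1-l}$, a compactly supported form with zero pull-back to $M$. By Stokes' theorem, $P_a$ depends only on the smooth manifold $Y_a^\circ$, up to diffeomorphisms equal to the identity on $M$. Now $Y_a^\circ$ is a compact manifold with some of its boundary components removed. There are countably many compact manifolds, and countably many isotopy classes of diffeomorphisms of $M$. The claim follows.

{\it (iii) $P_a$ vanishes to order at least $m$ at $b+\ii c$.} Choose the extensions as in \eqref{e:cut}. For $y\in\CC^3$, Stokes' theorem on $\tilde Y$ and the identity $\Omega^{m+1}=0$ give
\[
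P_a(b+\ii c+ty)=\int_{\tilde Y}(\Omega+t\tilde F_y)^{2m}=O(t^m).
\]

{\it (iv) Conclusion.} By (ii), for all but countably many $a\in\cA'$ we have $P_a=P_{a'}$ for infinitely many $a'$. The map $a\mapsto[b+\ii c]$ is a bijection from $S^2$ to the smooth conic $x_1^2+x_2^2+x_3^2=0$. By (iii), $P_a$ vanishes to order at least $m$ at infinitely many points of this conic. So it is divisible by $x_1^2+x_2^2+x_3^2$, and the quotient vanishes to order at least $m-1$ at the same points. Since $P_a$ is homogeneous of degree $2m$, after $m$ steps we obtain \eqref{e:fujiki}.
\end{proof}

For the rest of the proof we fix $a$ as in Lemma~\ref{l:fujiki}, and again assume $a=(1,0,0)$.

\begin{lemma}\label{l:theta}
There is a smooth closed real $(1,1)$-form $\theta$ on $\tilde Y$ which vanishes near $E$ and satisfies $\iota^*\theta=F_1$. Furthermore,
\begin{equation}\label{e:numbers}
\frac1{(2m)!}\int_{\tilde Y}\theta^{2m}=\int_{\tilde Y}\mu,\qquad
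\frac12\int_{\tilde Y}\theta^2\wedge\Theta=m\int_{\tilde Y}\mu.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be the $(0,2)$-part of $\tilde F_1$. Then $\dbar\alpha=0$. Also $\dbar\rho\wedge\alpha=0$ along $M$, because $F_1$ is $J_1$-invariant on $\ker\eta_1$. Let $\bar*$ be the conjugate linear Hodge star of $\gamma$. These two conditions say that the $(2m,2m-2)$-form $\bar*\alpha$ lies in the domain and in the kernel of $\dbar^*$.

The harmonic space of the $\dbar$-Neumann problem in this bidegree is isomorphic to $H^{2m-2}(\tilde Y\setminus M,K_{\tilde Y})$, see \cite{FK}. As $2m-2>0$ and $Y\setminus M$ is Stein, this group vanishes by the Grauert--Riemenschneider theorem \cite{GRi}. The Hodge decomposition of \cite{FK} now gives $\bar*\alpha=\dbar^*\tau$ for a smooth form $\tau$ in the domain of $\dbar^*$. Hence $\beta=\pm\bar*\tau$ is a smooth $(0,1)$-form with $\dbar\beta=\alpha$, and $\beta=h\,\dbar\rho$ along $M$ for a smooth function $h$.

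Subtracting $\dbar(h\rho)$, we make $\beta$ vanish along $M$. Near $E$ we have $\dbar\beta=0$, so $\beta=\dbar h'$ there, since $R^1\pi_*\mathcal O=0$. Subtracting $\dbar(\chi h')$, we make $\beta$ vanish near $E$ as well. Then $\theta=\tilde F_1-d(\beta+\bar\beta)$ has the required properties.

Apply Lemma~\ref{l:fujiki} to $\theta$ and the forms \eqref{e:cut}. By Stokes' theorem,
\[
\int_{\tilde Y}(x_1\theta+x_2\operatorname{Re}\Omega+x_3\operatorname{Im}\Omega)^{2m}=\mathrm{const}\cdot(x_1^2+x_2^2+x_3^2)^m.
\]
A standard triple satisfies $\Phi_x^{2m}=(2m)!\,(x_1^2+x_2^2+x_3^2)^m\mu$ pointwise. Comparing coefficients, we see that the integrals of the monomials of degree $2m$ in $\theta,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ have the same ratios as the corresponding monomials in a standard triple. Lemma~\ref{l:alg} gives \eqref{e:numbers}.
\end{proof}

Next we solve the Dirichlet problem. Closely related results near isolated singularities are proved in \cite{GGZ,Fu}. We need the form $\theta$ and smoothness up to $M$, so we include a proof by the method of \cite{CKNS}.

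\begin{lemma}\label{l:MA}
There is a bounded smooth function $u$ on $Y^\circ$ with $u|_M=0$ such that $\Phi=\theta+dd^cu$ is positive and $\Phi^{2m}=(2m)!\,\mu$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$ put $\theta_\varepsilon=\theta+\varepsilon\gamma$ and $\mu_\varepsilon=(2m)!\,\mu+\varepsilon\gamma^{2m}$. Consider on $\tilde Y$ the problem
\begin{equation}\label{e:MAeps}
\Phi_\varepsilon=\theta_\varepsilon+dd^cu_\varepsilon>0,\qquad \Phi_\varepsilon^{2m}=e^{\varepsilon u_\varepsilon}\mu_\varepsilon,\qquad u_\varepsilon|_M=0.
\end{equation}
By \cite[Theorem 1.1]{GL}, such a problem on a compact complex manifold with boundary has a smooth solution if it has a smooth subsolution with the same boundary values. The function $R\rho$ is a subsolution for $R=R(\varepsilon)$ large. Indeed, near $E$ we have $\theta_\varepsilon+R\,dd^c\rho\geq\varepsilon\gamma$ while $e^{\varepsilon R\rho}\to0$ as $R\to\infty$, and away from $E$ the form $dd^c\rho$ is uniformly positive. We now estimate $u_\varepsilon$, with constants $C$ independent of $\varepsilon$.

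{\it (i) A barrier.} Let $w=e^\psi-1$, so that $-1\leq w\leq 0$ and $dd^cw=e^\psi(\gamma+d\psi\wedge d^c\psi)$. In the coordinates of \eqref{e:psi} put $r=\min_{p\leq q}|z_p|$. Near $E$ we have $e^{2m\psi}\geq r^2/C$ and $|d\psi|_\gamma^2\geq r^{-2}/C$. Hence $(dd^cw)^{2m}\geq\gamma^{2m}/C$ on $Y^\circ$. Since $\theta$ vanishes near $E$, we can fix $B>0$, independent of $\varepsilon$, such that on $Y^\circ$
\begin{equation}\label{e:barrier}
\Psi_\varepsilon:=\theta_\varepsilon+B\,dd^cw\geq\varepsilon\gamma+\tfrac B2dd^cw,\qquad \Psi_\varepsilon^{2m}\geq2^{2m+1}\mu_\varepsilon.
\end{equation}

{\it (ii) The uniform estimate.} For $\delta>0$ the function $Bw-u_\varepsilon+\delta\psi$ vanishes on $M$ and tends to $-\infty$ at $E$. At a positive maximum we would have $u_\varepsilon<0$ and $\Psi_\varepsilon<\Phi_\varepsilon$, which contradicts \eqref{e:MAeps} and \eqref{e:barrier}. Thus $u_\varepsilon\geq Bw$. On the other hand, $\tr_\gamma dd^cu_\varepsilon\geq-C$. So $u_\varepsilon\leq h$, where $\tr_\gamma dd^ch=-C$ and $h|_M=0$. It follows that $|u_\varepsilon|\leq C$ on $\tilde Y$ and $|du_\varepsilon|\leq C$ on $M$. In particular we may assume $e^{\varepsilon u_\varepsilon}\leq2$.

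Write $\tr$ for the trace with respect to $\Phi_\varepsilon$, and put $\mathcal Dv=\tr dd^cv-\varepsilon v$. The inequality of arithmetic and geometric means and \eqref{e:barrier} give $\tr\Psi_\varepsilon\geq4m$. Therefore
\begin{equation}\label{e:Db}
\mathcal D(Bw-u_\varepsilon)\geq\tr\Psi_\varepsilon-2m\geq\tfrac12\tr\Psi_\varepsilon\geq 2m,\qquad \mathcal D\psi>0.
\end{equation}

{\it (iii) Derivatives.} Apply Cartan's Theorem A on $Y^+$ to the direct image of the sheaf of holomorphic vector fields vanishing on $E$. We obtain a finite dimensional space of real holomorphic vector fields on $\tilde Y$ which vanish on $E$ and span every tangent space of $Y^\circ$. Let $V$ lie in the unit ball of this space.

Locally $\mu/\gamma^{2m}$ is a positive smooth function times a monomial in $|z_1|^2,\dots,|z_q|^2$. Hence $V\log(\mu/\gamma^{2m})$ is smooth on $\tilde Y$. Consequently the function $\varphi=\Lie_V\mu_\varepsilon/\mu_\varepsilon$ and its derivative $V\varphi$ are bounded uniformly in $\varepsilon$. Differentiating \eqref{e:MAeps} once and twice along $V$, we find
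\[
\mathcal D(Vu_\varepsilon)=\varphi-\tr\Lie_V\theta_\varepsilon,\qquad
\mathcal D(VVu_\varepsilon)=V\varphi-\tr\Lie_V^2\theta_\varepsilon+|\Lie_V\Phi_\varepsilon|^2_{\Phi_\varepsilon}.
\]
By \eqref{e:barrier}, the forms $\pm\Lie_V\theta_\varepsilon$ and $\Lie^2_V\theta_\varepsilon$ are at most $C\Psi_\varepsilon$. Let $v$ be one of $\pm Vu_\varepsilon$ and $VVu_\varepsilon$. Then \eqref{e:Db} gives $\mathcal D\big(v+C(Bw-u_\varepsilon)+\delta\psi\big)>0$. The maximum principle, followed by $\delta\to0$, yields
\begin{equation}\label{e:v}
v\leq C+\max_M|v|.
\end{equation}

The choice $v=\pm Vu_\varepsilon$ bounds $du_\varepsilon$ on compact subsets of $Y^\circ$, in particular on a collar of $M$. The boundary estimate of \cite{CKNS} and \cite[Section 4]{GL} then bounds the second derivatives of $u_\varepsilon$ on $M$. That estimate uses barriers on half-balls centered on $M$, so its constant depends only on the data, the subsolution $Bw\leq u_\varepsilon$ and the $C^1$ norm of $u_\varepsilon$ in the collar. Now \eqref{e:v} with $v=VVu_\varepsilon$ bounds the real Hessian from above on compact subsets of $Y^\circ$. Its trace is bounded from below, so the whole Hessian is bounded there.

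Thus \eqref{e:MAeps} is uniformly elliptic on compact subsets of $Y^\circ$. The Evans--Krylov and Schauder estimates, in the interior and at the boundary, bound all derivatives. A subsequence of $u_\varepsilon$ converges smoothly on compact subsets of $Y^\circ$, including $M$, to the required function.
\end{proof}

We can now complete the proof of Theorem~\ref{t:exist}. Write $\eta=\eta_1$ and $L=L_a$, and define two functions on $M$ by
\[
t=du(N),\qquad \ell=d\eta(\xi_2,\xi_3)=G(L\xi_2,\xi_2).
\]
By \eqref{e:dcu} we have $\iota^*\Phi=F_1+d(t\eta)$. Restricting to $\ker\eta$ we see that $1+tL>0$. For $q\geq1$,
\begin{equation}\label{e:transgression}
\iota^*\Big(d^cu\wedge\sum_{l=0}^{q-1}\Phi^l\wedge\theta^{q-1-l}\Big)=q\int_0^t\eta\wedge(F_1+r\,d\eta)^{q-1}\,dr.
\end{equation}
At a point of $M$ take coordinates \eqref{e:standard} with $N=\partial/\partial x_1$, so that $\xi_2=\partial/\partial x_2$ and $\xi_3=\partial/\partial y_2$. The definition of $L$ and the last claim of Lemma~\ref{l:alg} give
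\[
\frac{\eta\wedge(F_1+r\,d\eta)^{2m-1}}{(2m-1)!}=\det(1+rL)\,d\sigma,\qquad
\eta\wedge(F_1+r\,d\eta)\wedge\iota^*\Theta=(1+r\ell)\,d\sigma,
\]
where $\det$ is the complex determinant on $\ker\eta$.

Apply Stokes' theorem on $\tilde Y$ to $\Phi_\varepsilon^{2m}-\theta_\varepsilon^{2m}$ and to $(\Phi_\varepsilon^2-\theta_\varepsilon^2)\wedge\Theta$, and let $\varepsilon\to0$ along the subsequence. The boundary terms converge, and their limits are computed by \eqref{e:transgression}. For the interior terms use \eqref{e:MAeps} in the first case and Fatou's lemma in the second. In view of \eqref{e:numbers} we obtain
\[
0=\int_M\int_0^t\det(1+rL)\,dr\,d\sigma,\qquad
\int_{Y^\circ}\big(\tfrac12\Phi^2\wedge\Theta-m\mu\big)\leq\int_M\int_0^t(1+r\ell)\,dr\,d\sigma.
\]
Together these give
\begin{equation}\label{e:key}
\int_{Y^\circ}\big(\tfrac12\Phi^2\wedge\Theta-m\mu\big)+\int_M\int_0^t\big(\det(1+rL)-1-r\ell\big)\,dr\,d\sigma\leq0.
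\end{equation}

The first integrand is non-negative by Lemma~\ref{l:alg}. For the second, note that $1+rL$ has $2m-1\geq3$ eigenvalues and that $1+r\ell$ lies between the smallest and the largest. If $r>0$, all eigenvalues exceed $1$, so $\det(1+rL)>1+r\ell$. If $t\leq r<0$, they all lie in $(0,1)$, so $\det(1+rL)<1+r\ell$. In both cases the integral from $0$ to $t$ is positive unless $t=0$.

Hence \eqref{e:key} forces $t=0$ on $M$, that is, $\iota^*\Phi=F_1$. It also forces equality in Lemma~\ref{l:alg} at every point. The closed forms $\Phi,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ are therefore a hyper-K\"ahler structure on $Y^\circ$ inducing $F_1,F_2,F_3$. Near $\Sigma$ we have $\Phi=dd^cu$ with $u$ bounded. This proves Theorem~\ref{t:exist}. \qed

\section{Uniqueness and smoothness of the filling}\label{S:unique}
We begin with uniqueness near the boundary.

\begin{lemma}\label{l:collar}
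Let two hyper-K\"ahler manifolds with boundary $M$ induce the given hypo structure, and let $a\in\cA$. Then the $J_a$-biholomorphism of collars extending the identity of $M$ preserves all three K\"ahler forms.
\end{lemma}

\begin{proof}
Identify the collars by (B). The two holomorphic symplectic forms agree along $M$, hence near $M$. So the two K\"ahler forms $\Phi,\Phi'$ of $J_a$ have the same volume form and the same pull-back to $M$.

Near a point of $M$ write $\Phi'-\Phi=dd^cv$ with $v$ smooth up to $M$, by solving the $d$- and $\dbar$-equations on a small strictly convex domain. The form $\iota^*d^cv$ is closed, so locally it equals $dv'$, and $v+\ii v'$ is a CR function. Subtract from $v$ the real part of its holomorphic extension. Then $v$ and $\iota^*d^cv$ vanish on $M$, and so does $dv$ by \eqref{e:dcu}. But $v$ solves the linear elliptic equation $dd^cv\wedge\sum_l\Phi^l\wedge(\Phi')^{2m-1-l}=0$. Uniqueness in the Cauchy problem gives $v=0$.
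\end{proof}

\begin{lemma}\label{l:extend}
Let $X$ be a hyper-K\"ahler filling and $a'\in S^2$. Every $J_{a'}$-holomorphic function on a collar of $M$ extends to a $J_{a'}$-holomorphic function on $X^\circ$.
\end{lemma}

\begin{proof}
Let $(X,J_a)=Y_a$ and let $\psi$ be as in Lemma~\ref{l:psi}. The Levi form of $\psi$ for $J_{a'}$ is $\mathcal E(A)=Dd\psi(A,A)+Dd\psi(J_{a'}A,J_{a'}A)$. For a unit vector $b'\perp a'$, the sum $\mathcal E(A)+\mathcal E(J_{b'}A)$ is $|A|^2$ times the trace of $Dd\psi$ on the quaternionic line through $A$. It does not depend on $a'$, and for $a'=a$ it is positive when $A\neq0$. So a $J_{a'}$-complex subspace on which $\mathcal E\leq0$ meets its image under $J_{b'}$ only in $0$, and has complex dimension at most $m$. Thus $\mathcal E$ has at least $m\geq2$ positive eigenvalues, and (C) applies.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Existence is Theorem~\ref{t:exist}. Let $X$ and $X'$ be two fillings, satisfying condition ii) of Definition~\ref{d:filling} for $a$ and $a'$ respectively. Embed the Stein space $(X'\setminus M,J_{a'})$ as a closed subvariety of some $\CC^r$. By Lemma~\ref{l:extend} and the identity theorem, the isomorphism of collars given by Lemma~\ref{l:collar} extends to a $J_{a'}$-holomorphic map $f:X^\circ\to X'$, which sends interior points to interior points. In the same way we obtain $f':X'^\circ\to X$.

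The set $T=f^{-1}(\Sigma')$ is a proper analytic subset, so $X^\circ\setminus T$ is connected. By real analyticity,
\begin{equation}\label{e:inverse}
f^*\Phi'_s=\Phi_s\quad\text{and}\quad f'\circ f=\mathrm{id}\qquad\text{on } X^\circ\setminus T.
\end{equation}

We claim that $T$ is empty. Suppose $p\in T$, and let $v$ be a bounded potential of $\Phi'_{a'}$ near $f(p)$. By normality $v$ extends as a psh function across $f(p)$ \cite{GRe}. Then $v\circ f$ is a bounded psh function near $p$, and it is a potential of $\Phi_{a'}$ outside $T$. Bounded pluriharmonic functions extend across $T$, so $v\circ f$ agrees almost everywhere, and hence everywhere, with a smooth strictly psh function. Since it is constant on $T$ near $p$, the point $p$ is isolated in $T$. By \eqref{e:inverse}, $f$ is then injective near $p$. As $X'$ is normal of the same dimension, $f$ is a local biholomorphism at $p$. This contradicts $f(p)\in\Sigma'$.

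The same argument applies to $f'$, so $f:X^\circ\to X'^\circ$ is an isomorphism of hyper-K\"ahler manifolds. It extends to a homeomorphism $X\to X'$, because the singular points correspond to the ends of the regular parts. This proves uniqueness. In particular, the fillings of Theorem~\ref{t:exist} all coincide, which gives the statement about generic $a$. It also shows that these $Y_a$ are smooth if $X$ is.

Conversely, let $Y_a$ be smooth for some $a\in\cA$, generic or not. By (D), $Y_{a'}$ is smooth for $a'$ near $a$, and we can take $a'$ generic. Hence $X$ is smooth. \qed

In the last case we have in addition
\begin{equation}\label{e:smooth}
(X,J_a)\cong Y_a.
\end{equation}
Indeed, the Remmert reduction $(X,J_a)\to Y_a$ pulls the form $\Omega$ of Lemma~\ref{l:Omega} back to $\Phi_b+\ii\Phi_c$, since the two agree along $M$. So it is a local biholomorphism with connected fibers.

\subsection{Proof of Theorem~\ref{t:hartogs}}
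Let $Y$ be a connected component of a regular sublevel set of a strictly psh exhaustion of $K$, so large that $C$ lies in its interior. Its boundary $M$ is a closed connected strictly pseudoconvex hypo manifold, and $Y$ is the Stein filling of $M_a$ for $a=(1,0,0)$. By Theorem~\ref{t:main} and \eqref{e:smooth}, $Y$ carries a smooth hyper-K\"ahler structure with first complex structure $J_1$ which induces this hypo structure. By Lemma~\ref{l:collar} it coincides with the given structure near $M$. The two glue to a hyper-K\"ahler structure on $K$. This agrees with the given one outside $Y$, and hence, by real analyticity, on the connected set $K\setminus C$. \qed

We record two further consequences. The second is a hyper-K\"ahler analogue of the theorem of Biquard quoted in the introduction, valid near any smooth filling.

\begin{cor}\hfill
\begin{enumerate}[i)]
\item Let $M$ be a closed connected strictly pseudoconvex hypersurface, for instance a strictly convex one, in a possibly incomplete hyper-K\"ahler manifold of dimension at least eight. Then a thin inner collar of $M$ extends to a unique compact hyper-K\"ahler space with boundary $M$.
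\item In a smooth family of hypo structures as in Theorem~\ref{t:main}, if one member has a smooth filling $X$, then the nearby members have smooth fillings diffeomorphic to $X$.
\end{enumerate}
\end{cor}

\begin{proof}
Part i) follows from Theorem~\ref{t:main} and Lemma~\ref{l:collar}. Part ii) follows from Theorem~\ref{t:main}, (D) and \eqref{e:smooth}.
\end{proof}

\section{QC manifolds with a circle symmetry}\label{S:qc}
In this section $(M,H)$ is a closed connected qc manifold of dimension $4n+3\geq7$, and $\eta_s,\omega_s,g$ denote qc data, with the conventions of \cite{IMV}. Thus $H=\bigcap\ker\eta_s$ and $d\eta_s=2\omega_s=2g(I_s\cdot,\cdot)$ on $H$. The local triple $\eta$ is determined by $H$ up to $\R_+\times SO(3)$. In dimension seven the existence of Reeb vector fields is assumed. The structure equations \cite{IV} can be written as
\begin{equation}\label{e:streq}
d\eta_i=2\omega_i-\eta_j\wedge\tau_k+\eta_k\wedge\tau_j,\qquad \tau_s=\alpha_s+\tfrac S2\eta_s,
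\end{equation}
where $\alpha_s$ are the $\mathfrak{sp}(1)$-connection forms and $S$ is the normalized qc scalar curvature.

Suppose a circle acts on $M$, preserves $H$, and has a nowhere horizontal generator $Q$. The qc coframes $\eta$ with $\eta(Q)=(1,0,0)$ form a circle bundle $P\to M$. We regard $\eta_s$ as tautological forms on $P$, where \eqref{e:streq} continues to hold. The generator $Z$ of the principal action is normalized by
\[
\Lie_Z\eta_1=0,\qquad \Lie_Z\eta_2=-2\eta_3,\qquad \Lie_Z\eta_3=2\eta_2,
\]
so that $\tau_1(Z)=-2$. The given action lifts to $P$, preserves the forms $\eta_s$ and commutes with $Z$. We write $Q$ also for the lifted generator.

\begin{dfn}\label{d:action}
Such an action is regular if its lift to $P$ is free, which is the case if it is free on $M$. It is positive if $\eta_1\wedge(d\eta_1)^{2n+1}$ is a positive multiple of $\eta_1\wedge\eta_2\wedge\eta_3\wedge\omega_1^{2n}$.
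\end{dfn}

For example, the Reeb circle of a 3-Sasakian manifold is positive, and positivity is preserved by small invariant deformations. By \cite{IMV}, $M$ itself is a qc-hypersurface of a hyper-K\"ahler manifold only if it is qc-conformal to a qc-Einstein space. The other circle quotient of $P$, however, can always be filled.

\begin{lemma}\label{l:twist}
For a positive regular action, the forms $d\eta_s$ descend to a strictly pseudoconvex hypo structure $F_s$ on the quotient $M'$ of $P$ by the lifted action. Every $a\perp(1,0,0)$ belongs to $\cA$.
\end{lemma}

\begin{proof}
The forms descend because $Q\lrcorner\, d\eta_s=\Lie_Q\eta_s=0$. Put $\lambda=\tau_1(Q)$. Solving the equations $Q\lrcorner\, d\eta_2=Q\lrcorner\, d\eta_3=0$ for $\tau_3$ and $\tau_2$ in \eqref{e:streq}, we find
\[
\tfrac12d\eta_1\equiv\omega_1+\eta_2\wedge(Q\lrcorner\,\omega_2)+\eta_3\wedge(Q\lrcorner\,\omega_3)+\lambda\,\eta_2\wedge\eta_3\mod\eta_1.
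\]
Taking the top power shows that positivity means $\lambda>g(Q_H,Q_H)$, where $Q_H$ is the horizontal part of $Q$.

Give $H\oplus\HH\oplus\HH$ the indefinite quaternion Hermitian metric $2g+|x|^2-|y|^2$. Regard $\eta$ and $\tau$ as $\operatorname{Im}\HH$-valued forms, and consider the injective linear map
\[
\jmath:T_pP\to H\oplus\HH\oplus\HH,\qquad \jmath(A)=\Big(A_H,\ \tfrac1{\sqrt2}(\eta-\tau)(A),\ \tfrac1{\sqrt2}(\eta+\tau)(A)\Big).
\]
By \eqref{e:streq}, it pulls the three fundamental forms back to $d\eta_s$. The vector $q=\jmath(Q)$ has square $2g(Q_H,Q_H)-2\lambda<0$. So the orthogonal complement $\Pi$ of its quaternionic line is positive definite of dimension $4n+4$. The equations $Q\lrcorner\, d\eta_s=0$ say that the image of $\jmath$ lies in $\R q\oplus\Pi$. Hence $T_pP/\R Q$ embeds as a hyperplane of $\Pi$, and $F_s$ is a hypo structure.

Mark the tensors of this structure by a prime. The field $Z$ descends to a nowhere vanishing field on $M'$ with $Z\lrcorner\, F_1=0$. So $Z=h\xi_1'$, and we orient $M'$ by requiring $h>0$. By \eqref{e:F},
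\begin{equation}\label{e:etas}
2\eta_2=Z\lrcorner\, F_3=h\eta_2',\qquad 2\eta_3=-Z\lrcorner\, F_2=h\eta_3'.
\end{equation}
For $a\perp(1,0,0)$ this gives $h\,d\eta_a'=2F_a$ on $\ker\eta'_a$, that is, $L_a=2/h>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:qc}}
Let $(X,G)$ be the hyper-K\"ahler filling of $M'$. By uniqueness, the circle action generated by $Z$ extends to an isometric action on $X$ with $\Lie_Z\Phi_1=0$, $\Lie_Z\Phi_2=-2\Phi_3$ and $\Lie_Z\Phi_3=2\Phi_2$. By Theorem~\ref{t:main} we have $(X,J_a)=Y_a$ for some $a\perp(1,0,0)$, and by the symmetry we may take $J_a=J_2$.

Recall that $H^l(X^\circ,M')=0$ for $l\leq3$. So there is a function $f$ with $df=-Z\lrcorner\,\Phi_1$ and $f|_{M'}=0$. With respect to $J_2$ we have $d^cf=Z\lrcorner\,\Phi_3$ and $dd^cf=2\Phi_2$. By \cite{GRe}, $f$ extends as a psh function across $\Sigma$, and so $f<0$ in the interior. Also $df\neq0$ on $M'$.

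The form $\eta_1$ is a connection on $P\to M'$ with curvature $F_1$. The same vanishing of cohomology shows that this bundle extends to a circle bundle $\hat P\to X^\circ$, and that $\eta_1$ extends to a connection $\vartheta_1$ with curvature $\Phi_1$. Let $\hat Z$ be the lift of $Z$ to $\hat P$ with $\vartheta_1(\hat Z)=f$. It preserves $\vartheta_1$, has no zeros, and equals the principal field $Z$ on $P$. After one period of $Z$, its flow covers the identity of $X^\circ$ and preserves the connection. It is therefore a constant rotation, which is trivial because it is trivial on $P$. So $\hat Z$ generates a locally free circle action, which is free near $P$. The quotient is an orbifold with smooth boundary $M$. Let $W$ be its interior.

Put $\vartheta_2=\frac12Z\lrcorner\,\Phi_3$, $\vartheta_3=-\frac12Z\lrcorner\,\Phi_2$ and $Z^\flat=G(Z,\cdot)$, and consider on $\hat P$ the tensor
\begin{equation}\label{e:QK}
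\hat g=\frac1{f^2}\Big(\frac14df^2+\sum_s\vartheta_s^2\Big)+\frac{g_P}{2|f|},\qquad
g_P=G-\frac{(2\vartheta_1-Z^\flat)^2}{2|f|+|Z|^2}.
\end{equation}
We use Haydys' HK/QK correspondence \cite{Hay} in the form of \cite[Theorem 2]{ACDM}. It states that, where $Z\neq0$ and $f<0$, this tensor is $\hat Z$-invariant, has kernel $\R\hat Z$, and induces a possibly indefinite quaternionic K\"ahler metric of reduced scalar curvature $-4$ on the local quotients. In our case $\hat g$ is smooth on the whole interior of $\hat P$ and positive definite on $\ker\vartheta_1$, which is transversal to $\hat Z$. By continuity it defines a quaternionic K\"ahler metric on all of $W$.

It remains to identify the conformal infinity. By \eqref{e:etas}, the forms $\vartheta_s$ restrict to $\eta_s$ on $P$. If $A\in TP$ is annihilated by all $\eta_s$, then $g_P(A,A)$ is the squared length of the $H'$-component of its image in $TM'$. The resulting isomorphism $H\to H'$ pulls $\omega'_s$ back to $2\omega_s$, so $g_P=2g$ on $H$. Thus \eqref{e:QK} is asymptotically quaternionic hyperbolic in the sense of \cite{Biq1,Du}, with defining function $|f|$ and conformal infinity $H$. In particular it is complete towards $M$. Since $X$ is compact, the only other ends of $W$ are those over the points of $\Sigma$. \qed

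\section{Appendix}
\begin{lemma}\label{l:app}
The forms $F_s$ and the orientation of a hypo manifold determine $\xi_s$, $\eta_s$, $H$, and the metric $g$ and the complex structures $I_s$ induced on $H$. All these tensors are smooth.
\end{lemma}

\begin{proof}
By \eqref{e:F}, the kernel of $F_s$ is the line $\R\xi_s$, and $H$ is the common kernel of the forms $\xi_s\lrcorner\, F_i$. If the vectors $\lambda_s\xi_s$ also satisfy the normalization $F_i(\xi_j,\xi_k)=1$, then $\lambda_1\lambda_2=\lambda_2\lambda_3=\lambda_3\lambda_1=1$, so $\lambda_1=\lambda_2=\lambda_3=\pm1$. The forms $\eta_s$ vanish on $H$ and are dual to the $\xi_s$, and the common sign is fixed by $\eta_1\wedge F_1^{2n+1}>0$. Finally, on $H$ we have $F_i(I_j\cdot,\cdot)=F_k$ and $g=F_1(\cdot,I_1\cdot)$. Each of these steps depends smoothly on the point.
\end{proof}

\end{document}
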